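\documentclass[oneside,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{cite}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\SVal}{\operatorname{SVal}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\lk}{\operatorname{lk}}

\title{A Symplectic Hadwiger Theorem}
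\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all continuous valuations on convex bodies in $\R^{2n}$ with the origin as an interior point that are invariant under the real symplectic group. They form a space of dimension $n+2$. A basis consists of the Euler characteristic and $n+1$ symplectic intrinsic volumes, which arise from a Steiner formula for characteristic segments. On polytopes, the same classification holds for Borel measurable valuations.
\end{abstract}

\hspace{0.4cm}{\small Mathematics subject classification: 52B45, 52A20, 22E41}

\section{Introduction}

A real function $\mu$ on a family of sets is called a valuation if
\[\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)\]
whenever all four sets belong to the family. The model for all classifications of valuations is due to Hadwiger \cite{Had}. It concerns the space $\cK^d$ of convex bodies in $\R^d$ with the Hausdorff metric.

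\begin{theorem}
The intrinsic volumes $V_0,\ldots,V_d$ form a basis of the space of continuous and rigid motion invariant valuations on $\cK^d$.
\end{theorem}

Here $V_0$ is the Euler characteristic and $V_d$ is the volume. Up to constants, the intrinsic volumes are the coefficients of Steiner's polynomial for the volume of parallel bodies.

A central problem of the subject is to find the corresponding theorem for the other classical geometries. For compact groups acting transitively on the sphere, Alesker \cite{Ale00} showed that the continuous valuations invariant under the group and under translations form a finite dimensional space. Bases are known, for example, for the unitary and special unitary groups \cite{Ale03,Ber}. Indefinite orthogonal groups were treated in \cite{AF,BF}. Very recently, Hadwiger's theorem was established on the sphere \cite{KnoS,WW} and in hyperbolic space \cite{KnoH}, and Knoerr \cite{KnoP} proved that on Euclidean polytopes continuity can be weakened to Borel measurability.

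For the special linear group, one can do without translations. Write $\cK_o^d$ and $\cP_o^d$ for the convex bodies and the polytopes that have the origin as an interior point. Completing work of Ludwig \cite{Lud} and Ludwig and Reitzner \cite{LR}, Haberl and Parapatits \cite{HP14} classified the upper semicontinuous $\SL(d)$-invariant valuations on both spaces. On $\cP_o^d$ these are spanned by $V_0(P)$, $V_d(P)$, and the polar volume $V_d(P^*)$. They later obtained the same conclusion for measurable valuations \cite{HP16}.

Symplectic geometry has so far had no intrinsic volumes. Faifman \cite{Fai} proved Hadwiger type theorems for generalized valuations on the contact sphere and on the dual Heisenberg algebra. He also showed that symplectic space itself has only the trivial valuations invariant under translations and the real symplectic group $\Sp(2n)$. This leaves open the symplectic counterpart of the centro-affine problem: which valuations on $\cK_o^{2n}$ are $\Sp(2n)$-invariant? For $n\geq2$ we know of no earlier classification, even for homogeneous or smooth valuations. We solve the problem for all continuous valuations.

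\begin{theorem}\label{main1}
Let $n\geq1$. A map $\mu:\cK_o^{2n}\to\R$ is a continuous and $\Sp(2n)$-invariant valuation if and only if there are constants $c,c_0,\ldots,c_n\in\R$ with
\[\mu(K)=cV_0(K)+c_0\Phi_0(K)+\cdots+c_n\Phi_n(K)\]
for every $K\in\cK_o^{2n}$. The constants are unique.
\end{theorem}

The functionals $\Phi_k$ are defined as follows. Let $\omega$ be the symplectic form, and let $K^\omega=\{y:\omega(x,y)\leq1\text{ for all }x\in K\}$ be the symplectic polar of $K$ (see \cite{BK}). If $x\in K$, $y\in K^\omega$, and $\omega(x,y)=1$, then $y$ is a characteristic (Reeb) vector of $\partial K$ at $x$. For $t\geq0$ put
\[K_t=K\cup\{x+sy:\ x\in K,\ y\in K^\omega,\ \omega(x,y)=1,\ 0\leq s\leq t\}.\]
We will prove the Steiner formula
\begin{equation}\label{steiner}
V_{2n}(K_t)=\Phi_0(K)+\Phi_1(K)t^2+\cdots+\Phi_n(K)t^{2n},
\end{equation}
and call its coefficients symplectic intrinsic volumes. The functional $\Phi_k$ is homogeneous of degree $2n-4k$. The extreme cases are $\Phi_0(K)=V_{2n}(K)$ and $\Phi_n(K)=V_{2n}(K^*)$, while the $n-1$ intermediate ones appear to be new. The rays which sweep out $K_t$ are those of Tabachnikov's outer symplectic billiard \cite{Tab}. For self-polar bodies, the boundary of $K_1$ was studied by Berezovik and Bialy \cite{BB}.

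Theorem \ref{main1} follows from a stronger statement about polytopes. In even dimensions, it also contains the polytopal theorems for $\SL(d)$ quoted above.

\begin{theorem}\label{main2}
Let $n\geq1$. The functionals $V_0,\Phi_0,\ldots,\Phi_n$ form a basis of the space of measurable and $\Sp(2n)$-invariant valuations on $\cP_o^{2n}$.
\end{theorem}

We prove this together with a characterization of volume on the space $\cP^{2n}$ of all polytopes. A valuation is simple if it vanishes on lower dimensional sets.

\begin{theorem}\label{main3}
Every simple, measurable, and $\Sp(2n)$-invariant valuation on $\cP^{2n}$ is a multiple of the volume.
\end{theorem}

Part of our proof parallels an argument of \cite{HP14}. There, the base of a double pyramid is held fixed and the apices are moved by shears. The resulting function satisfies Cauchy's equation, and a diagonal map normalizing the shears dictates the homogeneity of its solution. However, only a one parameter group of symplectic maps fixes a given linear hyperplane pointwise. We work with pyramids over faces of every odd dimension. Cauchy's equation is then replaced by its higher analogs, the cocycle identities of measurable group cohomology. We organize them by flag complexes, as Dupont \cite{Dup} does for scissors congruences. This yields a list of possible degrees of homogeneity. The list is too long, but its nonpositive part is sharp, and polarity gives the rest.

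\section{Preliminaries}

This section sets up notation and records the facts about groups that we use. For convex bodies we refer to Schneider \cite{Sch}. Measurable always means Borel measurable, and square brackets denote convex hulls.

A flat is a nonempty affine subspace, and its direction is the parallel linear subspace. A flag is a strictly increasing sequence of flats. We write $\cF(A)$ for the set of flats properly contained in a flat $A$, and $\cT$ for the set of flats in $\R^{2n}$ which miss the origin $o$.

We identify $\R^{2n}$ with $\C^n$ and take $\omega(x,y)=\langle ix,y\rangle$. For a linear subspace $E$, let $E^\omega$ be its $\omega$-orthogonal space. Then $E$ is symplectic if $E\cap E^\omega=\{o\}$, and isotropic if $E\subset E^\omega$. A flat with symplectic direction of dimension $2j$ carries the measure $v$ given by $\omega^j/j!$. For $j=0$ this is the counting measure.

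We have $K^\omega=iK^*$. Hence $K\mapsto K^\omega$ is a homeomorphism of $\cK_o^{2n}$ and of $\cP_o^{2n}$, and composition with it preserves valuations \cite[Section 1.6]{Sch}. It commutes with $\Sp(2n)$, and $(\lambda K)^\omega=\lambda^{-1}K^\omega$ for $\lambda>0$.

Let $I\neq\{o\}$ be isotropic. Write $\R^{2n}=I\oplus W\oplus I'$ with $I'$ isotropic and $W=(I\oplus I')^\omega$. The stabilizer of $I$ in $\Sp(2n)$ is
\begin{equation}\label{parabolic}
(\GL(I)\times\Sp(W))\ltimes N.
\end{equation}
The unipotent group $N$ induces on $I^\omega=I\oplus W$ exactly the shears $(x,w)\mapsto(x+l(w),w)$ with $l:W\to I$ linear. Let $\eta$ be the map which multiplies $I$, $W$, $I'$ by $2$, $1$, $\frac12$, respectively. It is central in $\GL(I)\times\Sp(W)$ and acts on the Lie algebra $\fn\cong\operatorname{Hom}(W,I)\oplus\operatorname{Sym}^2I$ of $N$ by the factors $2$ and $4$. If $I=\R r$, then $N$ is a Heisenberg group of dimension $2n-1$ and acts simply transitively on the hyperplane $\{\omega(\cdot,r)=1\}$. Both this hyperplane and the point $r$ have stabilizer $\Sp(W)\ltimes N$.

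All groups below are real linear algebraic groups, and so have finitely many components. For such a group $\Gamma$, let $H^q(\Gamma)$ be the cohomology of the complex of left invariant measurable functions $f:\Gamma^{q+1}\to\R$ with
\[df(g_0,\ldots,g_{q+1})=\sum_k(-1)^kf(g_0,\ldots,\widehat{g_k},\ldots,g_{q+1}).\]
In particular, $H^1(\R)$ is the space of measurable solutions of Cauchy's equation. Their linearity is a special case of the next theorem. It combines results of Moore \cite{Moo} and Austin and Moore \cite[Theorem A]{AM} with van Est's theorem \cite[Chapter IX]{BW}.

\begin{theorem}\label{vanest}
Let $M$ be a maximal compact subgroup of $\Gamma$, and let $\mathfrak m\subset\mathfrak g$ be the Lie algebras. Then $H^*(\Gamma)$ is isomorphic to the cohomology of the relative Lie algebra complex $(\Lambda^*(\mathfrak g/\mathfrak m)^*)^M$. The isomorphism respects products and homomorphisms of pairs $(\Gamma,M)$. In particular, $H^*(\Gamma)$ is finite dimensional and $H^*(\Gamma'\times\Gamma'')=H^*(\Gamma')\otimes H^*(\Gamma'')$.
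\end{theorem}

For the symplectic group one obtains the cohomology of the complex Lagrangian Grassmannian. The following facts are classical, see \cite{Bor} and \cite[Chapter II]{BW}.

\begin{theorem}\label{borel}
The algebra $H^*(\Sp(2n))$ is generated by classes $\gamma_k$ of degree $2k$, $1\leq k\leq n$. Restriction to $\Sp(2n-2)$ is surjective, and its kernel is the ideal generated by $\gamma_n$. The relative Lie algebra cohomology of $\Sp(2n)$ with coefficients in a nontrivial irreducible finite dimensional representation vanishes.
\end{theorem}

Now let $\Gamma$ act by affine maps, and let $X$ be an invariant set of flats with finitely many orbits of flags. Denote by $X_p$ the set of flags with $p$ members, so that $X_0$ consists of the empty flag. The free abelian groups $C_p(X)$ on the sets $X_p$ form a complex. Its boundary $\partial$ is the alternating sum over the omissions of one member. The $\Gamma$-invariant measurable functions on $\Gamma^{q+1}\times X_p$ form a double complex, whose total cohomology in degree $k=p+q$ we denote by $H^k(\Gamma,X)$. Note that $H^*(\Gamma,\emptyset)=H^*(\Gamma)$.

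We write $\Gamma_\sigma$ for the stabilizer of $\sigma$. The link $\lk A$ of $A\in X$ consists of the other members of $X$ which contain $A$ or are contained in $A$. We need four standard rules.

\begin{lemma}\label{rules}
\begin{enumerate}[(a)]
\item There is a natural spectral sequence which converges to $H^*(\Gamma,X)$ and has $E_1^{p,q}=\bigoplus H^q(\Gamma_\sigma)$, where $\sigma$ runs through representatives of the orbits in $X_p$. In particular, $H^*(\Gamma,X)$ is finite dimensional.
\item If $Y$ arises from $X$ by deleting the orbit of $A$, then there is a natural long exact sequence
\[H^{k-1}(\Gamma,Y)\to H^{k-1}(\Gamma_A,\lk A)\to H^k(\Gamma,X)\to H^k(\Gamma,Y).\]
\item Let $f:X\to X$ be equivariant and inclusion preserving, with $f(A)\supset A$ for all $A$ or $f(A)\subset A$ for all $A$. Then restriction from $X$ to $f(X)$ is an isomorphism in cohomology. If $X$ consists of one flat, then $H^*(\Gamma,X)=0$.
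\item Let $X=X'\cup X''$, where each flat in $X'$ is properly contained in each flat in $X''$. If $\Gamma=\Gamma'\times\Gamma''$, where $\Gamma'$ acts trivially on $X''$ and $\Gamma''$ acts trivially on $X'$, then $H^*(\Gamma,X)=H^*(\Gamma',X')\otimes H^*(\Gamma'',X'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed subgroup $S$, a measurable section of $\Gamma\to S\backslash\Gamma$ provides a measurable map $\Gamma\to S$ which commutes with left multiplication by $S$. Any two equivariant substitutions of the group variables are chain homotopic by the prism operator. Thus, for $S$-invariant cochains, it does not matter whether these variables range over $\Gamma$ or over $S$. This is Shapiro's lemma. Together with the filtration by $p$, it gives (a).

In (b), the quotient $C(X)/C(Y)$ is the direct sum of the complexes $C(\lk B)$, shifted by one, where $B$ runs through the orbit of $A$. Cochains extend from $Y$ to $X$ by zero, and Shapiro's lemma gives the sequence.

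In (c), the map $f$ is measurable because it is continuous on each orbit. The prism operator $(A_1,\ldots,A_p)\mapsto\sum_k(-1)^k(A_1,\ldots,A_k,fA_k,\ldots,fA_p)$ is an equivariant homotopy between $f$ and the identity, both on $X$ and on $f(X)$. Here sequences with repetitions count as zero. For a single flat, $\partial:C_1\to C_0$ is an isomorphism.

In (d) we have $C(X)=C(X')\otimes C(X'')$. By Theorem \ref{vanest}, the cross product of cochains is an isomorphism on the terms $E_1$ from (a).
\end{proof}

The finiteness assumption holds in our setting. This is known (see \cite{Mat}), but the proof is short.

\begin{lemma}\label{finite}
The group $\Sp(2n)$ has finitely many orbits on the flags in $\R^{2n}$.
\end{lemma}

\begin{proof}
It suffices to treat complete flags $(x+E_k)_k$, where $E_k$ is a linear subspace of dimension $k$. Let $l$ be minimal with $E_l\not\subset E_1^\omega$, and let $L_1$ be spanned by $E_1$ and a vector in $E_l\setminus E_1^\omega$. For $k\geq l$ we have $L_1\subset E_k$. For $1\leq k<l$ we have $E_1\subset E_k\subset E_1\oplus L_1^\omega$. So each $E_k$ is the sum of its intersections with $L_1$ and $L_1^\omega$. By induction, there are $\omega$-orthogonal symplectic planes $L_1,\ldots,L_n$ with $E_k=\bigoplus_j(E_k\cap L_j)$ for all $k$.

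For each $j$, exactly one line occurs among the spaces $E_k\cap L_j$. Choose a symplectic basis of $L_j$ whose first vector spans this line, and such that the component of $x$ in $L_j$ is zero or a basis vector. In the resulting basis of $\R^{2n}$ there are only finitely many possibilities for the flag.
\end{proof}

Finally, we keep track of homogeneity. A map $\delta$ which normalizes $\Gamma$ and preserves $X$ acts on $H^*(\Gamma,X)$ through
\[\delta^*f(g_0,\ldots,g_q,\sigma)=f(\delta g_0\delta^{-1},\ldots,\delta g_q\delta^{-1},\delta\sigma).\]
If $\delta\in\Gamma$, this is the equivariant substitution $g\mapsto g\delta^{-1}$, so $\delta^*$ is the identity in cohomology.

Let $\Gamma$ be the stabilizer of a flag $\sigma$ in $\Sp(2n)$. The divisible group of positive dilations acts trivially on the finite set of orbits of flags. Hence some $\delta\in2\cdot\Sp(2n)$ fixes $\sigma$, and $\delta^*$ does not depend on its choice. The \emph{weights} of $H^k(\Gamma,X)$ are the numbers $\log_2|\lambda|$, where $\lambda$ runs through the eigenvalues of $\delta^*$, with algebraic multiplicity. The sets $X$ that occur will all be preserved by $\delta$. The maps in Lemma \ref{rules} commute with $\delta^*$, and weights add in (d).

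\section{Proof of the Main Results}

We first construct the valuations $\Phi_k$. Then we express invariant valuations as cohomology classes, study the effect of shears, and bound the dimension by induction on $n$. Throughout, $G=\Sp(2n)$. We write $\Val_n$ for the space of valuations in Theorem \ref{main2}, and $\SVal_n$ for the space of simple valuations in Theorem \ref{main3}.

\subsection{The Steiner Formula}

Let $K\in\cK_o^{2n}$ and $z\in\R^{2n}$. Call $x\in K$ a \emph{foot} of $z$ in $K$ if
\[\omega(x'-x,z-x)\leq0\qquad\text{for all }x'\in K.\]
This says that the maximum of $\omega(\cdot,z-x)$ on $K$ is $s=\omega(x,z)$. So either $z=x$, or $s>0$ and $y=(z-x)/s$ satisfies $y\in K^\omega$ and $\omega(x,y)=1$. Consequently,
\begin{equation}\label{foot}
K_t=\{z:\ z\text{ has a foot }x\text{ in }K\text{ with }\omega(x,z)\leq t\}.
\end{equation}

\begin{lemma}\label{feet}
Every point has a foot in $K$, and almost every point has only one.
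\end{lemma}

\begin{proof}
Let $p_K$ be the metric projection onto $K$. By Brouwer's theorem, the map $x\mapsto p_K(x-i(z-x))$ has a fixed point, and this is a foot of $z$. If $x$ and $x'$ are feet of $z$ and $z'$, then adding the two defining inequalities gives $\omega(x'-x,z'-z)\geq0$. So the set valued map sending $-iz$ to the feet of $z$ is monotone. Such a map has at most one value at almost every point \cite[Theorem 2.2]{AA}.
\end{proof}

The next proof follows the usual construction of support measures \cite[Chapter 4]{Sch}. For a proper face $F$ of $P\in\cP_o^{2n}$, put $F^\diamond=\{y\in P^\omega:\omega(x,y)=1\text{ for all }x\in F\}$.

\begin{theorem}\label{existence}
There are continuous $G$-invariant valuations $\Phi_0,\ldots,\Phi_n$ on $\cK_o^{2n}$ which satisfy \eqref{steiner}. We have $\Phi_0=V_{2n}$, and for $P\in\cP_o^{2n}$ and $k\geq1$,
\begin{equation}\label{faces}
\Phi_k(P)=\sum_Fv(F)\,v([o,F^\diamond]),
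\end{equation}
where the sum extends over the faces of dimension $2n-2k$ with symplectic direction.
\end{theorem}

\begin{proof}
The set $P_t$ is the union of $\operatorname{int}P$ and the sets $\operatorname{relint}F+t[o,F^\diamond]$. A point in two of these sets has two feet, so the overlaps are null sets. If $F$ has direction $E$, then $[o,F^\diamond]$ spans $E^\omega$. Hence $F$ contributes no volume unless $E$ is symplectic. In that case, Lebesgue measure is the product of the measures $v$ on $E$ and $E^\omega$. This proves \eqref{steiner} and \eqref{faces} for polytopes.

By Lemma \ref{feet}, the function $s_K(z)=\omega(x,z)$, where $x$ is the foot of $z$ in $K$, is defined almost everywhere. Let $K^l\to K$. Accumulation points of feet of $z$ in $K^l$ are feet of $z$ in $K$. Thus $s_{K^l}\to s_K$ almost everywhere. For fixed $t$ the sets $K^l_t$ are uniformly bounded. By \eqref{foot}, we get $V_{2n}(K^l_t)\to V_{2n}(K_t)$ whenever $\{s_K=t\}$ is a null set, hence for all but countably many $t$.

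Apply this to polytopes $K^l$. It follows that the coefficients $\Phi_k(K^l)$ converge, and that \eqref{steiner} holds with the limits for all but countably many $t$. It holds for $t=0$, and by monotonicity for all $t>0$. Applying the same convergence to arbitrary sequences shows that the $\Phi_k$ are continuous. They are invariant since $(\phi K)_t=\phi K_t$ for $\phi\in G$.

Let $e_K(x,z)$ be $1$ if $x$ is a foot of $z$ in $K$, and $0$ otherwise. If $K\cup L$ is convex, then
\[e_{K\cup L}(x,z)+e_{K\cap L}(x,z)=e_K(x,z)+e_L(x,z).\]
For $x\in K\cap L$, this holds because the support functions of $K\cup L$ and $K\cap L$ are the maximum and the minimum of those of $K$ and $L$. For $x\in K\setminus L$, it holds because $K\cup L$ and $K$ agree near $x$. The other cases are symmetric or trivial. Summing over all $x$ with $\omega(x,z)\leq t$ gives $1_{(K\cup L)_t}+1_{(K\cap L)_t}=1_{K_t}+1_{L_t}$ almost everywhere. So the $\Phi_k$ are valuations.
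\end{proof}

By \eqref{faces} and continuity, $\Phi_k$ is homogeneous of degree $2n-4k$, and $\Phi_n(K)=V_{2n}(K^\omega)=V_{2n}(K^*)$.

\begin{lemma}\label{products}
For $C_1,\ldots,C_n\in\cP_o^2$, the product $C_1\times\cdots\times C_n\subset\C^n$ satisfies
\[\Phi_k(C_1\times\cdots\times C_n)=\frac{2^k}{(2k)!}\sum_{|S|=k}\ \prod_{j\in S}V_2(C_j^*)\prod_{j\notin S}V_2(C_j),\]
where $S\subset\{1,\ldots,n\}$. The restrictions of $V_0,\Phi_0,\ldots,\Phi_n$ to such products are linearly independent.
\end{lemma}

\begin{proof}
A face $F$ in \eqref{faces} is a product of vertices $x_j$ of $C_j$ for $j\in S$ and of the polygons $C_j$ for $j\notin S$, where $|S|=k$. The simplex $[o,F^\diamond]$ is the convex hull of the $k$ triangles $[o,x_j^\diamond]$. Its volume is $2^k/(2k)!$ times the product of their areas. Summation gives the formula. If each $C_j$ is replaced by $\sqrt{a_j}\,C_j$, the $n+2$ functionals become nonzero Laurent polynomials in $a_1,\ldots,a_n$, no two of which share a monomial.
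\end{proof}

\subsection{Valuations and Flags}

Put $d=2n$. Let $\Pi$ and $\Pi_o$ be the groups generated by the indicator functions of the polytopes in $\cP^d$ and $\cP_o^d$, respectively, where functions that agree almost everywhere are identified. Cutting polytopes by hyperplanes shows that a simple valuation on $\cP^d$ induces a homomorphism on $\Pi$. Such cuts lead out of $\cP_o^d$, so $\Pi_o$ needs a separate argument.

\begin{lemma}\label{extension}
For every valuation $\mu:\cP_o^d\to\R$ there is a homomorphism $\Pi_o\to\R$ with $1_P\mapsto\mu(P)$.
\end{lemma}

\begin{proof}
For a linear functional $f$, put $P_f=P\cap\{f\leq1\}$ and $D_f\mu(P)=\mu(P)-\mu(P_f)$. The operators $D_f$ commute. We claim that
\begin{equation}\label{difference}
D_{f_1}\cdots D_{f_k}\mu(P)=0\qquad\text{if }P\subset\{f\leq1\}\text{ for some }f\in[f_1,\ldots,f_k].
\end{equation}
This is trivial for $k=1$. For $k=2$ it is the valuation property, since $P=P_{f_1}\cup P_{f_2}$. For $k>2$, choose $g\in[f_1,f_2]$ with $f\in[g,f_3,\ldots,f_k]$. The case $k=2$ gives $D_{f_1}D_{f_2}\mu(Q_g)=0$ for all $Q\in\cP_o^d$, that is, $D_{f_1}D_{f_2}\mu=D_gD_{f_1}D_{f_2}\mu$. Hence
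\[D_{f_1}\cdots D_{f_k}\mu=D_{f_1}D_{f_2}\,(D_gD_{f_3}\cdots D_{f_k}\mu).\]
By induction, the function in parentheses vanishes on all members of $\cP_o^d$ contained in $P$. This proves \eqref{difference}.

Suppose that $\sum_la_l1_{P_l}=0$ almost everywhere. Let $\{f_j=1\}$, $1\leq j\leq m$, be the facet hyperplanes of the $P_l$, and let $Q\in\cP_o^d$ contain all $P_l$. For $S\subset\{1,\ldots,m\}$ put
\[Q_S=Q\cap\bigcap_{j\in S}\{f_j\leq1\},\qquad b(S)=\Bigl(\prod_{j\notin S}D_{f_j}\Bigr)\mu(Q_S).\]
We have $P_l=Q_{S_l}$ for suitable sets $S_l$. M\"obius inversion gives $\mu(P_l)=\sum_{S\supset S_l}b(S)$, so
\[\sum_la_l\mu(P_l)=\sum_Sb(S)\sum_{l:\,S_l\subset S}a_l.\]
Consider the set $Q_S\cap\bigcap_{j\notin S}\{f_j>1\}$. If it is nonempty, then it has interior points. The inner sum is the value of $\sum_la_l1_{P_l}$ on this set, and so is zero. If the set is empty, the minimax theorem yields a convex combination of the $f_j$, $j\notin S$, which is at most $1$ on $Q_S$. Then $b(S)=0$ by \eqref{difference}. Thus $\sum_la_l\mu(P_l)=0$.
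\end{proof}

For a $d$-dimensional polytope $P$, define
\[z(P)=\sum\pm(\aff F_0,\ldots,\aff F_{d-1}).\]
The sum runs over the chains of faces with $\dim F_k=k$. The sign is the orientation of the simplex formed by the centroids of $P,F_0,\ldots,F_{d-1}$. Clearly, $z(\phi P)=\phi z(P)$ if $\det\phi>0$. For the set of all flats, the next lemma is due to Dupont \cite{Dup}. Our proof uses the bases of bounded regions of Bj\"orner and Wachs \cite{BjW}.

\begin{lemma}\label{cycles}
The complexes $C(\cF(\R^d))$ and $C(\cT)$ are exact in degrees less than $d$. The rule $1_P\mapsto z(P)$ identifies $\Pi$ and $\Pi_o$, respectively, with their groups of $d$-cycles.
\end{lemma}

\begin{proof}
Let $X$ be $\cF(\R^d)$ or $\cT$. Let $\cH$ be a finite set of hyperplanes in $X$ whose normals span $\R^d$. Write $U$ for their union and $Y\subset X$ for the set of their nonempty intersections. Every finite subset of $X$ lies in some such $Y$.

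Choose a point in each member of $Y$ and extend affinely. This defines a map from the order complex of $Y$ to $U$, whose homotopy class does not depend on the choices. For $A\in Y$, it maps the contractible subcomplex of flats contained in $A$ into the contractible set $A$. By the Mayer--Vietoris argument for the two coverings indexed by $\cH$, it is an isomorphism in homology. Therefore
\[H_p(C(Y))\cong\widetilde H_{p-1}(U)\cong H_p(\R^d,U)\cong\bigoplus_RH_p(R,\partial R),\]
where $R$ runs through the closed regions of $\cH$. An unbounded region contains no line, so its boundary is contractible and it contributes nothing. Hence $C(Y)$ is exact below degree $d$. Since $C_{d+1}(Y)=0$, the $d$-cycles correspond to the integer combinations of indicator functions of bounded regions. If all facet hyperplanes of $P$ belong to $\cH$, we may choose the centroids of the faces of $P$ as points. This shows that $z(P)$ corresponds to $1_P$.

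It remains to check that $1_R\in\Pi_o$ for bounded $R$ if $X=\cT$. Take $Q\in\cP_o^d$ with $R\subset Q$. Almost everywhere, $1_R$ is the product of $1_Q$ with factors $1_{\{f\leq1\}}$ and $1-1_{\{f\leq1\}}$, where the $f$ are linear. Expanding the product finishes the proof.
\end{proof}

\begin{theorem}\label{identify}
The spaces $H^k(G,\cT)$ and $H^k(G,\cF(\R^{2n}))$ vanish for $k<2n$, and
\[H^{2n}(G,\cT)\cong\Val_n,\qquad H^{2n}(G,\cF(\R^{2n}))\cong\SVal_n.\]
Under these isomorphisms, $\delta^*\mu(P)=\mu(2P)$, and restriction to $\cT$ corresponds to restriction to $\cP_o^{2n}$.
\end{theorem}

\begin{proof}
Let $X$ be one of the two sets of flats. The sets $X_p$ are semialgebraic. Call a homomorphism $h:C_p(X)\to C_{p'}(X)$ tame if $X_p$ has a countable partition into semialgebraic sets, on each of which $h(\sigma)$ is a finite sum $\sum_la_lh_l(\sigma)$ with fixed integers $a_l$ and semialgebraic maps $h_l$ into $X_{p'}$. Sums and compositions of tame homomorphisms are tame.

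We construct tame homomorphisms $s:C_p(X)\to C_{p+1}(X)$ for $p<d$ with $\partial s+s\partial=\mathrm{id}$. Suppose that $s$ is defined below degree $p$. For $\sigma\in X_p$, the chain $\sigma-s\partial\sigma$ is a cycle. By Lemma \ref{cycles}, it equals $\partial\sum_la_l\tau_l$ for some integers $a_l$ and flags $\tau_l$. For a fixed tuple of integers, this equation is a semialgebraic condition on $\sigma$ and the $\tau_l$, on each piece of a partition for $s\partial$. There are countably many tuples. Taking the first one for which a solution exists and using semialgebraic choice \cite[Chapter 6]{vdD}, we obtain $s$ in degree $p$.

In degree $d$, the same argument gives
\begin{equation}\label{choice}
\sigma-s\partial\sigma=\sum_la_l\,z(P_l(\sigma))
\end{equation}
on each of countably many semialgebraic pieces. Here the vertices of $P_l(\sigma)$ depend semialgebraically on $\sigma$, and $P_l(\sigma)\in\cP_o^d$ if $X=\cT$.

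By setting $g_0$ equal to the identity, we identify invariant measurable functions on $G^{q+1}\times X_p$ with arbitrary measurable functions on $G^q\times X_p$. Composition with $s$ preserves measurability. So for fixed $q$ the complex is exact in degrees $p<d$, and a function in degree $d$ is a coboundary precisely if it vanishes on all cycles. It follows that $H^k(G,X)=0$ for $k<d$. Moreover, $H^d(G,X)$ is the space of $G$-invariant homomorphisms on the $d$-cycles which are induced by measurable functions $\varphi:X_d\to\R$.

By Lemma \ref{cycles}, such a homomorphism is determined by the invariant valuation $\varphi\circ z$. This valuation is measurable, since the vertices of a polytope can be listed measurably. Conversely, let $\mu$ belong to $\Val_n$ or $\SVal_n$. By Lemmas \ref{extension} and \ref{cycles}, it induces an invariant homomorphism $\tilde\mu$ on the $d$-cycles. The function $\varphi(\sigma)=\tilde\mu(\sigma-s\partial\sigma)$ induces $\tilde\mu$, and it is measurable by \eqref{choice}. The last two assertions are clear from the construction, with $\delta=2\,\mathrm{id}$.
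\end{proof}

\subsection{Shears}

The following lemma resembles the homogeneity argument for shears in \cite{HP14}.

\begin{lemma}\label{shear}
Let $A=I\times A'$, where $I\neq\{o\}$ is a vector space and $A'$ is an affine space. Let $\Gamma=Z\ltimes N$ with $N$ unipotent, and let $\delta$ commute with $Z$ and normalize $N$. Suppose that the group generated by $\Gamma$ and $\delta$ acts affinely on $A$, that $\Gamma$ has finitely many orbits of flags, and that
\begin{enumerate}[(i)]
\item $Z$ acts by maps $(x,a)\mapsto(\phi x,\psi a)$ with $\phi$ linear;
\item $N$ induces exactly the shears $(x,a)\mapsto(x+l(a),a)$ with $l:A'\to I$ affine;
\item $\delta$ acts by $(x,a)\mapsto(\lambda x,a)$ for some $\lambda>1$, and its action on $\fn$ is diagonalizable with eigenvalues greater than $1$.
\end{enumerate}
Then all eigenvalues of $\delta^*$ on $H^*(\Gamma,\cF(A))$ are real and greater than $1$.
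\end{lemma}

\begin{proof}
Let $Y\subset\cF(A)$ consist of the flats $I_1\times A_1$ with $I_1$ a linear subspace of $I$. They are fixed by $\delta$. For $B\in\cF(A)$, let $\bar B\in Y$ be the product of the intersection of $I$ with the direction of $B$ and the projection of $B$ to $A'$. The map $B\mapsto\bar B$ is $N$-invariant, commutes with $Z$, and is the identity on $Y$.

Given a flag $B_1\subset\cdots\subset B_p$, we can choose an affine map $l:A'\to I$ whose graph over the projection of $B_k$ lies in $B_k$ for each $k$. Indeed, define it on the projection of $B_1$ and extend step by step. The shear by $-l$ maps every $B_k$ to $\bar B_k$. Thus each $\Gamma$-orbit of flags contains exactly one $Z$-orbit of flags $\sigma$ in $Y$. For these flags, $\Gamma_\sigma=Z_\sigma\ltimes N_\sigma$.

As $N_\sigma$ is unipotent, a maximal compact subgroup $M$ of $Z_\sigma$ is maximal compact in $\Gamma_\sigma$. So $H^*(\Gamma_\sigma)$ is the cohomology of
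\[\bigl(\Lambda^*(\mathfrak z_\sigma/\mathfrak m)^*\otimes\Lambda^*\fn_\sigma^*\bigr)^M.\]
On this complex $\delta^*$ is diagonalizable with eigenvalues at least $1$. Restriction maps the eigenspace for $1$ isomorphically onto the complex of $Z_\sigma$.

Now compare the spectral sequences of Lemma \ref{rules}(a) for $(\Gamma,\cF(A))$ and $(Z,Y)$. They split into generalized eigenspaces of $\delta^*$. Hence all eigenvalues on $H^*(\Gamma,\cF(A))$ are at least $1$, and the generalized eigenspace for $1$ is isomorphic to $H^*(Z,Y)$. The latter vanishes by Lemma \ref{rules}(c), applied to the maps
\[I_1\times A_1\ \mapsto\ \{o\}\times A_1\ \mapsto\ \{o\}\times A'.\]
Note that $\{o\}\times A'$ belongs to $Y$ because $I\neq\{o\}$.
\end{proof}

Let $A\in\cT$ have direction $E$, and put $I(A)=E\cap(\lin A)^\omega$. We call $A$ \emph{regular} if $I(A)=\{o\}$, and \emph{singular} otherwise. Singular flats turn out to be negligible. The argument is of the type called ``center kills'' in \cite{Dup}.

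\begin{lemma}\label{singular}
If $A\in\cT$ is singular, then $H^*(G_A,\cF(A))=0$.
\end{lemma}

\begin{proof}
The space $I=I(A)$ is isotropic and preserved by $G_A$. Moreover, $A\subset I^\omega$ and $A+I=A$. In the notation of \eqref{parabolic}, we thus have $A=I\times A'$ with a flat $A'\subset W$, and
\[G_A=Z\ltimes N,\qquad Z=\GL(I)\times\Sp(W)_{A'}.\]
Since $o\notin A'$, every affine map $A'\to I$ extends to a linear map on $W$. So Lemma \ref{shear} applies with $\delta=\eta$. But $\eta\in G_A$, hence $\eta^*$ is the identity. Therefore the cohomology is zero.
\end{proof}

\begin{lemma}\label{positive}
Let $H\subset\R^{2n}$ be a hyperplane which misses the origin. Then
\[H^k(G,\cF(\R^{2n}))\cong H^{k-1}(G_H,\cF(H))\]
for all $k$, and all weights of these spaces are positive.
\end{lemma}

\begin{proof}
Delete from $\cF(\R^{2n})$ the orbit of $H$, that is, all hyperplanes missing the origin. The remaining set has vanishing cohomology by Lemma \ref{rules}(c), applied to $B\mapsto\lin B\mapsto\{o\}$. Lemma \ref{rules}(b) gives the isomorphism.

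We prove positivity by induction on $n$. Write $H=\{\omega(\cdot,r)=1\}$, choose $p\in H$, and use \eqref{parabolic} with $I=\R r$ and $I'=\R p$. Then $H=p+W+\R r$ and $G_H=\Sp(W)\ltimes N$. Weights can be computed with $\delta=2\eta$, which fixes $p$ and preserves $H$ and $p+W$. If $n=1$, then $G_H$ is the translation group of the line $H$, and Lemma \ref{shear} applies with $A'$ a point.

Let $n\geq2$. A hyperplane of $H$ which is not parallel to $r$ has symplectic direction $E$ and meets $E^\omega$ in one point $q$. Hence it equals $q+\lin\{q,r\}^\omega$. These hyperplanes therefore form the $G_H$-orbit of $p+W$, whose stabilizer is $\Sp(W)$. Let $Y$ be the rest of $\cF(H)$. Lemma \ref{rules}(b) gives an exact sequence
\[H^{k-1}(\Sp(W),\cF(W))\to H^k(G_H,\cF(H))\to H^k(G_H,Y).\]
The first space has positive weights by induction. The map $B\mapsto B+\R r$ sends $Y$ to itself, and by Lemma \ref{rules}(c) it identifies the third space with $H^k(G_H,\cF(H/\R r))$. On $H/\R r\cong W$, the group $N$ induces all translations, $\Sp(W)$ acts linearly, and $\delta$ is multiplication by $2$. By Lemma \ref{shear}, with $A'$ a point, the third space has positive weights as well.
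\end{proof}

\subsection{Pyramids}

We begin with the contribution of an apex. Regard $\R^{2m}\setminus\{o\}$ as a set of zero dimensional flats, and put
\[\cE_m^k=H^k(\Sp(2m),\R^{2m}\setminus\{o\}).\]
For $m=0$, this is $\R$ in degree $0$ and vanishes otherwise. For $m=1$, the weight $-2$ below is the degree found for the solution of Cauchy's equation in the planar case of \cite{HP14}.

\begin{lemma}\label{apex}
Let $m\geq1$. Then $\cE_m^k=0$ for $k<2m$. The only possible weights of $\cE_m^{2m}$ are $0$ and $-2m$, each with multiplicity at most one.
\end{lemma}

\begin{proof}
Let $J=\Sp(W)\ltimes N$ be the stabilizer of a point $r\neq o$. Lemma \ref{rules}(b) gives the exact sequence
\begin{equation}\label{apexseq}
H^{k-1}(\Sp(2m))\to H^{k-1}(J)\to\cE_m^k\to H^k(\Sp(2m))\to H^k(J),
\end{equation}
whose outer maps are restrictions, up to sign. All weights of $H^*(\Sp(2m))$ are zero, because $2\,\mathrm{id}$ commutes with $\Sp(2m)$. Weights of $H^*(J)$ can be computed with $\delta=2\eta^{-1}$, which fixes $r$.

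We have $\fn\cong W\oplus\R$. Let $\theta$ be the coordinate on the center, normalized so that $d\theta=\omega|_W$. The $\Sp(W)$-invariant part of $\Lambda^*\fn^*$ has the basis $\omega^l$, $\theta\wedge\omega^l$, where $0\leq l\leq m-1$. By complete reducibility, the invariant part of $H^*(\fn)$ is therefore spanned by $1$ and the volume form $\theta\wedge\omega^{m-1}$. The latter has degree $2m-1$. Its weight is $-2m$, since $\delta$ has determinant $2^{-2m}$ on $\fn$.

By Theorems \ref{vanest} and \ref{borel}, the Hochschild--Serre spectral sequence \cite[Chapter I]{BW} for $H^*(J)$ has the terms $H^a(\Sp(W))\otimes H^b(\fn)^{\Sp(W)}$. The projection $J\to\Sp(W)$ splits, so the restriction $H^k(J)\to H^k(\Sp(W))$ is surjective. We conclude that it is bijective for $k\leq2m-2$. For $k=2m-1$, its kernel has dimension at most one and weight $-2m$.

By Theorem \ref{borel}, the restriction $H^k(\Sp(2m))\to H^k(\Sp(W))$ is bijective for $k\leq2m-1$, and its kernel for $k=2m$ is spanned by $\gamma_m$. Hence $H^k(\Sp(2m))\to H^k(J)$ is bijective for $k\leq2m-2$. For $k=2m-1$ it is injective, with a cokernel of dimension at most one and weight $-2m$. For $k=2m$ its kernel has dimension at most one. Now apply \eqref{apexseq}.
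\end{proof}

Next, we show that a regular flat of even dimension has a canonical apex.

\begin{lemma}\label{regular}
\begin{enumerate}[(a)]
\item A flat $B\in\cT$ of odd dimension is regular precisely if $\lin B$ is symplectic.
\item If $A\in\cT$ is regular of even dimension, then its direction $E$ is symplectic. Let $p_A$ be the unique point of $A\cap E^\omega$. A hyperplane of $A$ is regular precisely if it misses $p_A$.
\item The regular flats of a given dimension form one $G$-orbit.
\item If $B$ is regular of odd dimension, then $p\mapsto\aff(B\cup\{p\})$ is a bijection from $(\lin B)^\omega\setminus\{o\}$ onto the set of regular flats which contain $B$ as a hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\in\cT$ have direction $E$, and put $L=\lin A$. Since $E$ is a hyperplane of $L$, the flat $A$ is regular precisely if the radical $L\cap L^\omega$ is zero or is a line not contained in $E$. The dimension of the radical has the same parity as $\dim L$. This gives (a).

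If $A$ is regular of even dimension, the radical meets $A$ in one point $p$. Then $L=E\oplus\R p$, so $E$ is symplectic and $p=p_A$. A linear hyperplane of $L$ is symplectic precisely if it misses $p$. Together with (a), this gives (b).

In (c), a regular flat of odd dimension is given by a symplectic subspace and a nonzero linear functional on it. One of even dimension is given by a symplectic subspace $E$ and a nonzero vector in $E^\omega$. By Witt's theorem, $G$ is transitive on such data.

In (d), the linear hull of $A=\aff(B\cup\{p\})$ is $\lin B\oplus\R p$, with radical $\R p$. So $A$ misses the origin and is regular with $p_A=p$. Conversely, if $A$ is regular and has $B$ as a hyperplane, then $p_A\in(\lin B)^\omega\setminus\{o\}$ and $A=\aff(B\cup\{p_A\})$.
\end{proof}

Let $\cT_j$ be the set of flats in $\cT$ of dimension at most $2j$. Thus $\cT_0=\R^{2n}\setminus\{o\}$ and $\cT_n=\cT$. Each step of this filtration splits into a base and an apex.

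\begin{lemma}\label{pyramid}
For $1\leq j\leq n$ there is an exact sequence
\[0\to\SVal_j\otimes\,\cE_{n-j}^{2n-2j}\to H^{2n}(G,\cT_j)\to H^{2n}(G,\cT_{j-1})\]
which respects weights. For $j=n$, the injection is the restriction map $\SVal_n\to\Val_n$.
\end{lemma}

\begin{proof}
We pass from $\cT_j$ to $\cT_{j-1}$ by deleting, in this order,
\begin{enumerate}[(1)]
\item the singular flats of dimension $2j$,
\item the regular flats of dimension $2j-1$,
\item the regular flats of dimension $2j$,
\item the singular flats of dimension $2j-1$.
\end{enumerate}
For $j=n$, only step (2) occurs. We apply Lemma \ref{rules}(b) to one orbit at a time.

In steps (1) and (4), the link of a deleted flat $A$ is $\cF(A)$. By Lemma \ref{singular}, these steps do not change the cohomology. In step (3), Lemma \ref{regular}(b) shows that the link of $A$ is $\cF(A)$ without the hyperplanes missing $p_A$. The group $G_A$ fixes $p_A$. Applying Lemma \ref{rules}(c) to $B\mapsto\aff(B\cup\{p_A\})\mapsto\{p_A\}$, we see that step (3) does not change the cohomology either.

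Step (2) deletes the orbit of a single flat $B$. Put $L=\lin B$, so that $G_B=\Sp(L)_B\times\Sp(L^\omega)$. By Lemma \ref{regular}(d), the link of $B$ consists of $\cF(B)$ and the flats $\aff(B\cup\{p\})$ with $p\in L^\omega\setminus\{o\}$. The first factor of $G_B$ fixes the apex $p$, and the second one fixes the base $B$ pointwise. Lemma \ref{rules}(d) and Lemma \ref{positive}, applied in $L$, give
\[D^k:=H^{k-1}(G_B,\lk B)\cong\bigoplus_{a+b=k}H^a(\Sp(2j),\cF(\R^{2j}))\otimes\cE_{n-j}^b.\]
Altogether we obtain exact sequences
\[H^{k-1}(G,\cT_{j-1})\to D^k\to H^k(G,\cT_j)\to H^k(G,\cT_{j-1}).\]
By Theorem \ref{identify} and Lemma \ref{apex}, we have $D^k=0$ for $k<2n$ and $D^{2n}=\SVal_j\otimes\,\cE_{n-j}^{2n-2j}$. Also $H^k(G,\cT_0)=\cE_n^k=0$ for $k<2n$. By induction on $j$, the space $H^k(G,\cT_j)$ vanishes for all $j$ and all $k<2n$. The case $k=2n$ is then the asserted sequence.

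For $j=n$, a hyperplane has the same link in $\cT$ as in $\cF(\R^{2n})$. The last claim thus follows from the naturality in Lemma \ref{rules}(b) and from Theorem \ref{identify}.
\end{proof}

\subsection{The Induction}

The planar case of Theorem \ref{main3} is elementary.

\begin{lemma}\label{planar}
The space $\SVal_1$ is spanned by $V_2$.
\end{lemma}

\begin{proof}
Let $\mu\in\SVal_1$. Triangles with a vertex at $o$ and area $a$ are all $\SL(2)$-equivalent, so $\mu$ takes a value $f(a)$ on them. Cutting such a triangle by a line through $o$ shows that the measurable function $f$ satisfies Cauchy's equation. Hence $f$ is linear. These triangles generate $\Pi$.
\end{proof}

\noindent\emph{Proof of Theorems \ref{main2} and \ref{main3}.}
Let $n\geq1$, and assume that Theorem \ref{main3} holds in the dimensions $2j$ with $1\leq j<n$. For these $j$, the space $\SVal_j$ is one dimensional of weight $2j$. By Lemmas \ref{apex} and \ref{pyramid}, the weights of $H^{2n}(G,\cT_{n-1})$, with multiplicity, are contained in the list
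\begin{equation}\label{list}
2j,\quad 4j-2n,\qquad j=0,\ldots,n-1.
\end{equation}
By Lemma \ref{pyramid} for $j=n$, the weights of $\Val_n$ consist of those of $\SVal_n$ and a part of this list. The weights of $\SVal_n$ are positive by Lemma \ref{positive}.

Let $a$ be the number of negative weights of $\Val_n$, and let $b$ be the multiplicity of the weight zero. From \eqref{list} we read off that
\[a\leq\tfrac{n+1}{2},\ \ b\leq1\quad\text{for odd }n,\qquad\quad a\leq\tfrac n2,\ \ b\leq2\quad\text{for even }n.\]
Composition with $P\mapsto P^\omega$ is an automorphism of $\Val_n$ which conjugates $\delta^*$ to its inverse. So there are exactly $a$ positive weights, and
\[\dim\Val_n=2a+b\leq n+2.\]
Theorem \ref{existence} and Lemma \ref{products} provide $n+2$ linearly independent elements. This proves Theorem \ref{main2} in dimension $2n$.

Now let $\mu\in\SVal_n$. As a function of any one of the polygons $C_j$, the value $\mu(C_1\times\cdots\times C_n)$ belongs to $\SVal_1$. By Lemma \ref{planar}, there is a constant $c$ such that $\mu-cV_{2n}$ vanishes on all these products. By Theorem \ref{main2} and Lemma \ref{products}, it vanishes on $\cP_o^{2n}$. Since restriction is injective by Lemma \ref{pyramid}, we get $\mu=cV_{2n}$. This completes the induction. \qed

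\medskip
\noindent\emph{Proof of Theorem \ref{main1}.}
By Theorem \ref{existence}, every combination of $V_0,\Phi_0,\ldots,\Phi_n$ is a continuous invariant valuation. Conversely, a continuous invariant valuation agrees on $\cP_o^{2n}$ with exactly one such combination, by Theorem \ref{main2}. Since $\cP_o^{2n}$ is dense in $\cK_o^{2n}$, the two agree everywhere. \qed

\section{Corollaries}

We close with three consequences. The first one shows that polarity reverses the order of the symplectic intrinsic volumes.

\begin{theorem}
A continuous and $\Sp(2n)$-invariant valuation on $\cK_o^{2n}$ is determined by its values on centered ellipsoids. Moreover,
\[\Phi_k(K^*)=\Phi_{n-k}(K)\]
for all $K\in\cK_o^{2n}$ and $0\leq k\leq n$.
\end{theorem}

\begin{proof}
Let $E=\{x\in\C^n:\sum_j|x_j|^2/a_j\leq1\}$. The characteristic vector at $x\in\partial E$ has the coordinates $y_j=ix_j/a_j$. Thus $x\mapsto x+sy$ maps $\partial E$ onto the boundary of the ellipsoid with parameters $a_j+s^2/a_j$. These ellipsoids increase with $s$, so
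\begin{equation}\label{ellipsoid}
\sum_{k=0}^n\Phi_k(E)t^{2k}=\frac{\pi^n}{n!}\prod_{j=1}^n\Bigl(a_j+\frac{t^2}{a_j}\Bigr).
\end{equation}
Hence $V_0,\Phi_0,\ldots,\Phi_n$ are linearly independent on ellipsoids, and Theorem \ref{main1} gives the first claim. Multiplication by $i$ is symplectic, so $K\mapsto\Phi_k(K^*)=\Phi_k(K^\omega)$ is a continuous invariant valuation. Since $E^*$ has the parameters $1/a_j$, it agrees with $\Phi_{n-k}$ on the ellipsoids in \eqref{ellipsoid}, and therefore everywhere.
\end{proof}

By \eqref{ellipsoid}, a combination which involves one of $\Phi_1,\ldots,\Phi_{n-1}$ is not constant on the centered ellipsoids of a given volume. So Theorem \ref{main2} recovers the classification of measurable $\SL(2n)$-invariant valuations on $\cP_o^{2n}$ from \cite{HP14,HP16}.

The second consequence characterizes the individual functionals. It is the symplectic counterpart of Ludwig's theorem \cite{Lud}.

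\begin{theorem}
Let $\mu:\cP_o^{2n}\to\R$ be a nonzero measurable and $\Sp(2n)$-invariant valuation which is homogeneous of degree $q$. If $q\neq0$, then $q=2n-4k$ for some $k\in\{0,\ldots,n\}$, and $\mu$ is a multiple of $\Phi_k$. If $q=0$, then $\mu$ is constant for odd $n$, and a combination of $V_0$ and $\Phi_{n/2}$ for even $n$.
\end{theorem}

\begin{proof}
By Theorem \ref{main2}, we have $t^q\mu=cV_0+\sum_kc_kt^{2n-4k}\Phi_k$ for all $t>0$. The claim follows from the linear independence of $V_0,\Phi_0,\ldots,\Phi_n$.
\end{proof}

Finally, we return to translation invariance. The following result carries Faifman's theorem \cite{Fai} on symplectic space over to valuations which are merely measurable and defined only on polytopes.

\begin{theorem}
A map $\mu:\cP^{2n}\to\R$ is a measurable, translation and $\Sp(2n)$-invariant valuation if and only if it is a linear combination of $V_0$ and $V_{2n}$.
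\end{theorem}

\begin{proof}
Such combinations clearly have the stated properties. Conversely, write $\mu=cV_0+\sum_kc_k\Phi_k$ on $\cP_o^{2n}$. If $C\in\cP_o^2$ is a translate of the unit square, then Lemma \ref{products} gives
\[\mu(C\times\cdots\times C)=c+\sum_{k=0}^nc_k\frac{2^k}{(2k)!}\binom nkV_2(C^*)^k.\]
The left side does not depend on the translate, while $V_2(C^*)$ takes infinitely many values. Hence $c_1=\cdots=c_n=0$. By translation invariance, $\mu-cV_0-c_0V_{2n}$ vanishes on all full dimensional polytopes. A lower dimensional polytope $P$ is the intersection of $P+[o,u]$ and $P+[-u,o]$ for any $u$ not parallel to $P$. These two polytopes and their convex union have larger dimension than $P$. Downward induction on the dimension completes the proof.
\end{proof}

Theorem \ref{main2} also shows that an upper semicontinuous and $\Sp(2n)$-invariant valuation on $\cK_o^{2n}$ is a combination of $V_0,\Phi_0,\ldots,\Phi_n$ plus a nonnegative valuation which vanishes on polytopes. For the special linear group, the latter are the surface areas classified in \cite{LR}. We do not determine them for the symplectic group.

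\end{document}
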